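\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Question}{Question}
\newtheorem*{Organization}{Organization}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\That}{\widehat{T}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
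\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Prescribing the Lifts of a Blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension at least $3$. Which lifts of $X$ survive a blow-up? We show that they can be prescribed. Every smooth projective family containing $X$, over a base of finite type over $\ZZ$, becomes \'etale locally the universal deformation of its fiber after blowing up finitely many points and then finitely many disjoint curves. For example, over $\overline{\FF}_p$, every lift of $X$ to an Artinian local ring is the blow-down of the universal deformation of such a blow-up.

Neither the bound on the dimension nor the number of blow-ups can be lowered. As a byproduct, every smooth projective variety of dimension at least $3$ over $\overline{\QQ}$ has an infinitesimally rigid blow-up.
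\end{abstract}

\maketitle

\section{Introduction}

It has been known since Serre's example \cite{serre} that a smooth projective variety in positive characteristic may have no lift to characteristic zero. For smooth surfaces, the existence of a lift depends only on the function field. Liedtke and Satriano \cite[Theorem 1.1]{LS} proved that this is no longer so in dimension $d\geq3$. For $d\geq5$, they found a blow-up of $\PP^d_k$ without a lift to $W_2(k)$, and another one without a formal lift to any ramified extension of $W(k)$.

One implication holds in every dimension. If $Y\to X$ is a birational morphism of smooth proper varieties, then every lift of $Y$ blows down to a lift of $X$, see \cite{BW}, \cite{CvS} and \cite[Propositions 2.1 and 2.2]{LS}. This gives a map of deformation functors $\Def_Y\to\Def_X$. In this paper, we ask what else is true of it.

\begin{Question}\label{question}
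Let $X$ be a smooth projective variety of dimension $d\geq3$. Which maps $\Def_Y\to\Def_X$ arise from smooth blow-ups $Y$ of $X$? In particular, which lifts of $X$ are induced by lifts of $Y$?
\end{Question}

The closest earlier work is that of Achinger and Zdanowicz \cite[Theorem 3.1]{AZ}. They blow up $\PP^3$ in its $\FF_p$-rational points and then in its $\FF_p$-rational lines, and obtain a threefold that lifts to no ring in which $p\neq0$. Vakil \cite{vakil} showed that every singularity of finite type over $\ZZ$ occurs, up to smooth factors, on the Hilbert scheme of smooth surfaces in $\PP^5$. It therefore occurs, up to smooth factors, on the deformation space of a blow-up of $\PP^5$. Both results concern a rigid $X$, whose own moduli play no role. In the opposite direction, van Dobben de Bruyn \cite{vDdB} constructed a variety that is not dominated by any smooth projective variety lifting to characteristic zero.

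Our main result is that every map coming from a projective family occurs, with no smooth factor and with no condition on $X$. For a scheme $T$ of finite type over $\ZZ$ and a point $t\in T(k)$, we write $\That$ for the formal neighborhood of $t$. We call $Y$ a \emph{two-step blow-up} of $X$ if it is obtained by blowing up finitely many points and then finitely many disjoint smooth curves.

\begin{Theorem}\label{thm:main}
Let $k$ be an algebraically closed field, let $T$ be a scheme of finite type over $\ZZ$, and let $t\in T(k)$. Let $\X\to T$ be a smooth projective morphism whose fiber $X$ over $t$ is connected and of dimension $d\geq3$. After replacing $T$ by an \'etale neighborhood of $t$, there exist blow-ups
$$
 \Y\,\to\,\X'\,\to\,\X,
$$
first in disjoint sections and then in disjoint curves that are smooth over $T$, such that the fiber $Y$ of $\Y$ over $t$ satisfies $H^0(Y,\Theta_Y)=0$ and the classifying map
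$$
 \That\,\to\,\Def_Y
$$
is an isomorphism.
\end{Theorem}

Under this isomorphism, $\Def_Y\to\Def_X$ is the classifying map of the given family $\X$. For the lifting problem, we obtain the following.

\begin{Corollary}\label{cor:lifting}
Let $X$ be any smooth projective variety of dimension $d\geq3$ over an algebraically closed field $k$ of characteristic $p>0$.
\begin{enumerate}
\item Some two-step blow-up of $X$ lifts to no Artinian local ring in which $p\neq0$. In particular, it lifts neither to $W_2(k)$ nor formally to any extension of $W(k)$.
\item If $X$ lifts to $W_n(k)$, then some two-step blow-up of $X$ lifts to $W_n(k)$, but to no Artinian local ring in which $p^n\neq0$.
\item Let $k=\overline{\FF}_p$, and let $X_A$ be any lift of $X$ to an Artinian local ring $A$. Then some two-step blow-up of $X$ has universal deformation ring $A$, and its universal deformation is a blow-up of $X_A$.
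\end{enumerate}
\end{Corollary}

Taking the family to be constant, or the base to be as small as possible, gives two further consequences.

\begin{Corollary}\label{cor:rigid}
Let $d\geq3$.
\begin{enumerate}
\item For every $(T,t)$ as above, there is a two-step blow-up $Y$ of $\PP^d_k$ with $\Def_Y\cong\That$.
\item Every smooth projective variety of dimension $d$ over $\overline{\QQ}$ or $\overline{\FF}_p$ has a two-step blow-up $Y$ with $H^0(Y,\Theta_Y)=H^1(Y,\Theta_Y)=0$.
\end{enumerate}
\end{Corollary}

For example, $W(k)[p^{1/e}]$ is the universal deformation ring of a smooth rational threefold, for every $p$ and $e$. Part (2) is in the spirit of Paranjape's extension of Belyi's theorem \cite{paranjape}, by which a surface over $\overline{\QQ}$ is a cover of $\PP^2$ branched within a rigid divisor. Here, the rigid object is a birational model of the variety itself.

The theorem fails for $d=2$, where every lift of $X$ is induced by a lift of any given smooth blow-up, see \cite[Propositions 2.2 and 3.1]{LS}. It is also sharp in two other respects.

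\begin{Theorem}\label{thm:sharp}
Let $k$ be algebraically closed.
\begin{enumerate}
\item If $k$ has positive characteristic, then no blow-up of $\PP^3_k$ in a single smooth center has universal deformation ring $W_n(k)$, for any $n\geq1$.
\item Let $X$ be smooth and projective of dimension $d\geq3$ with $H^2(X,\OO_X)=0$. A subfunctor of $\Def_X$ is the image of $\Def_Y$ for some smooth projective $Y$ with a birational morphism to $X$ if and only if it is the image of $\That$ for some family as in Theorem \ref{thm:main}.
\end{enumerate}
\end{Theorem}

If $H^2(X,\OO_X)\neq0$, then $\Def_Y$ need not be algebraizable, and we do not classify the non-algebraizable cases. We also do not decide whether a single blow-up suffices for $d\geq4$.

To prove Theorem \ref{thm:main}, we choose a finite map $\X\to\PP^d_T$ and pull back a configuration of points and lines. That two-step blow-ups remember incidences is the idea of \cite{AZ}. That incidences can express arbitrary equations goes back to von Staudt and Mn\"ev \cite{mnev}, see \cite{lafforgue} and \cite{LV} for schemes. From these we also take the device of shifting by a general parameter. Such constructions have free parameters, and $X$ has moduli of its own, and both must be removed. We fix the parameters by means of a large grid of torsion points, using a Galois argument of Boxall \cite{boxall} and a variant of the linearity test of Blum, Luby and Rubinfeld \cite{BLR}. We fix the moduli of $X$ by means of one additional curve of large degree.

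\begin{Organization}
In Section \ref{sec:blowups} we identify the deformations of a two-step blow-up with those of a configuration of points and curves. In Section \ref{sec:lines} we construct configurations in $\PP^d$ whose deformation functor is $\That$. In Section \ref{sec:pullback} we pull them back to $\X$ and prove Theorem \ref{thm:main}. The remaining statements are proved in Section \ref{sec:consequences}.
\end{Organization}

\section*{Notation and Conventions}

The field $k$ is algebraically closed. We put $\Lambda=W(k)$ in positive characteristic and $\Lambda=k$ otherwise. The letter $A$ denotes an Artinian local $\Lambda$-algebra with maximal ideal $\mm$ and residue field $k$. Inductions on $A$ proceed along surjections $A\to A_0$ with kernel of length one. The tangent sheaf of $X$ is $\Theta_X$.

We let $\That(A)$ be the set of morphisms $\Spec A\to T$ extending $t$. This functor is pro-represented by the completed local ring of $T\times\Spec\Lambda$ at $t$, and it does not change on passing to an \'etale neighborhood. Let $R$ be the strict henselization of $T$ at $t$. Every $\tau\in\That(A)$ defines a homomorphism $\tau:R\to A$, and $\tau^*$ denotes base change along it. \emph{Reduction} means base change to $k$. For a smooth $R$-scheme, the reductions of its $R$-points are dense among its $k$-points, so general choices can always be made over $R$.

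\section{Blow-ups of configurations}\label{sec:blowups}

In this section, we record how a two-step blow-up deforms. The result is a mild extension of \cite[Proposition 2.2]{LS} and \cite[\S3 and Proposition 4.3]{AZ}.

\begin{Definition}
Let $X$ be smooth and projective of relative dimension $d\geq3$ over a local ring. A \emph{configuration} in $X$ consists of finitely many disjoint sections, the \emph{marked points}, and finitely many closed subschemes that are smooth of relative dimension $1$, the \emph{marked curves}, such that
\begin{enumerate}
\item a marked point either lies on a given marked curve or is disjoint from it, and
\item the scheme-theoretic intersection of two marked curves is a union of marked points.
\end{enumerate}
\end{Definition}

By Nakayama's lemma, sections and smooth curves form a configuration if and only if their reductions do and every incidence of a point and a curve in the reduction holds over the base. A \emph{deformation} of a configuration over $k$ is a configuration over $A$ that reduces to it. After blowing up the marked points, the strict transforms of the marked curves are smooth and disjoint. Blowing these up, we obtain the \emph{blow-up of the configuration}. Its formation commutes with base change.

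\begin{Proposition}\label{prop:blowup}
Let $Y$ be the blow-up of a configuration $\Gamma$ in a smooth projective variety $X$ over $k$. Blowing up is an equivalence from the groupoid of deformations of $(X,\Gamma)$ over $A$ to that of $Y$.
\end{Proposition}

\begin{proof}
First, let $f:X'\to X$ be the blow-up in a smooth center $Z$ of codimension at least $2$, with normal bundle $N$ and exceptional divisor $g:E\to Z$. The exact sequence
$$
 0\,\to\,\Theta_{X'}\,\to\,f^*\Theta_X\,\to\,g^*N/\OO_E(-1)\,\to\,0
$$
shows that $Rf_*\Theta_{X'}$ is the sheaf $\ker(\Theta_X\to N)$ of vector fields tangent to $Z$. Let $U\subset X$ be open and affine. Then $(U,Z\cap U)$ has a unique deformation over $A$. Since $H^1(f^{-1}U,\Theta_{X'})=0$, every deformation of $f^{-1}U$ is isomorphic to its blow-up. By induction on $A$, the two deformations have the same infinitesimal automorphisms. Gluing, we find that deformations of $(X,Z)$ are equivalent to deformations of $X'$.

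We apply this to both steps. Let $X'_A$ be the blow-up of $X_A$ in deformations $P_A$ of the marked points, let $C$ be a marked curve, and let $C'_A\subset X'_A$ be a deformation of its strict transform. The map $C'_A\to X_A$ is a closed immersion because its reduction is. If $P\in C$, then the exceptional divisor over $P_A$ cuts out a relative Cartier divisor of degree $1$ on $C'_A$. This is a section, and it maps to $P_A$. Thus the image $C_A$ contains $P_A$, and $C'_A$ is its strict transform by the universal property of blowing up. So deformations of the strict transforms correspond to deformations of the marked curves that preserve the incidences.
\end{proof}

\section{Configurations of lines with prescribed deformations}\label{sec:lines}

In this section, we work in $\PP^d$ with $d\geq3$. The result is stated in \S\ref{subsec:statement}. In \S\ref{subsec:chains} we reduce the task of fixing free parameters to that of fixing certain torsion points. In \S\ref{subsec:equations} we encode the equations of $T$, and in \S\ref{subsec:grid} we fix the torsion points.

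\subsection{Admissible configurations}\label{subsec:statement}

Throughout the section, we are given
\begin{itemize}
\item a hypersurface $B\subset\PP^d_k$, and an open subset $\Omega$ of the Grassmannian of lines such that every point outside $B$ lies on a line in $\Omega$;
\item a smooth curve $\Sigma\subset\PP^d_k$, and points $q_1,\dots,q_m\in\PP^d(R)$ whose reductions are distinct points of $\Sigma\smallsetminus B$.
\end{itemize}

\begin{Definition}
A configuration $K$ of points and lines in $\PP^d_k$ is \emph{admissible} if its points lie outside $B$, its lines lie in $\Omega$, and adding $\Sigma$ gives a configuration in which the marked points on $\Sigma$ are exactly the reductions of the $q_i$. A configuration $\K$ of points and lines in $\PP^d_R$ is \emph{admissible} if it contains the $q_i$ and its reduction $K$ is admissible.
\end{Definition}

Since $d\geq3$, a general point or a general line may be added to an admissible configuration without creating any incidence. A general line through a marked point $z$ may be added too, and it meets the configuration and $\Sigma$ only in $z$. These conditions are open. Hence, when several objects vary in an irreducible family, we may check them one at a time.

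We choose general coordinates on $\PP^d_R$. We call the coordinate points $e_0,\dots,e_d$ \emph{vertices} and the lines joining them \emph{edges}. Together with the $q_i$, they form an admissible configuration. All configurations below contain this one.

\begin{Theorem}\label{thm:lines}
There is an increasing sequence of admissible configurations $\K_r$ in $\PP^d_R$, defined for $r\gg0$, with the following properties.
\begin{enumerate}
\item Every deformation of $K_r$ in $\PP^d_A$ equals $\gamma\cdot\tau^*\K_r$ for a unique $\tau\in\That(A)$ and a unique $\gamma\in\PGL_{d+1}(A)$ reducing to the identity.
\item Every marked line contains a marked point. The marked points can be listed, starting with $e_0$ and $e_1$, so that each further point lies on two marked lines, each of which contains an earlier point.
\item For $i=0,1$, the lines through $e_i$ that belong to some $K_r$ are dense among all lines through $e_i$.
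\end{enumerate}
\end{Theorem}

Let $\GG\subset\PP^d_k$ be the torus on which no coordinate vanishes. The \emph{spokes} of a point $g\in\GG$ are the $d+1$ lines $\overline{ge_i}$. The next lemma uses the argument of \cite{boxall}.

\begin{Lemma}\label{lem:boxall}
There is a prime $\nu$, invertible in $k$, such that the points of $B\cap\GG$ of $\nu$-power order lie in a closed subset $B'\subset B$ of codimension at least $2$ in $\PP^d_k$.
\end{Lemma}

\begin{proof}
No vertex lies on $B$, so the equation of a component of $B$ of degree $n$ involves every monomial $x_i^n$. Comparing these coefficients, we see that only finitely many $\eta\in\GG$ carry a component of $B$ onto a component of $B$. Choose $\nu$ invertible in $k$ such that none of them has order $\nu$. Then $B\cap\eta^{-1}B$ has codimension at least $2$ for every $\eta$ of order $\nu$.

Let $k_1\subset k$ be a finitely generated field of definition for $B$. The image of its cyclotomic character in $\ZZ_\nu^\times$ is closed and infinite, so it contains $1+\nu^{r_0}\ZZ_\nu$ for some $r_0\geq1$. If $g\in B$ has order $\nu^r$ with $r>r_0$, then $\eta=g^{\nu^{r-1}}$ has order $\nu$, and $\eta g$ is conjugate to $g$ over $k_1$. Thus $g\in B\cap\eta^{-1}B$. There are only finitely many $\eta$ of order $\nu$, and only finitely many points of order dividing $\nu^{r_0}$.
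\end{proof}

From now on, a \emph{torsion point} is a point of $\GG$ of $\nu$-power order. Torsion points are dense. Roots of unity of $\nu$-power order lift uniquely to $R$ and to every $A$. So vertices, torsion points and their spokes have \emph{canonical} lifts, which are preserved by every $\tau$. Let $\GG_0\subset\GG$ be the dense open set of points all of whose spokes lie in $\Omega$ and miss $B'$.

\subsection{Chains and anchors}\label{subsec:chains}

Let $c_1,\dots,c_d$ be linearly independent vectors, and put $z_j=c_1+\dots+c_j$. The points $c_j$ and $z_j$, together with the lines $\overline{z_{j-1}c_j}\ni z_j$ for $2\leq j\leq d$, form a configuration. Indeed, consecutive lines meet in a point $z_j$, and the other pairs are disjoint. We call it a \emph{chain} with \emph{anchors} $c_1,\dots,c_d$ and \emph{end point} $z_d$.

In every deformation of a chain, the end point lies on the hyperplane spanned by the anchors, and the chain is determined by its anchors and its end point. To \emph{attach} a chain to a marked point $z$ means to add a chain with end point $z$, together with all spokes of its anchors.

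\begin{Lemma}\label{lem:chain}
Let $z$ be a marked point of an admissible configuration over $k$, and assume that it is not a vertex. Attaching a general chain to $z$ gives an admissible configuration and creates only the prescribed incidences.
\end{Lemma}

\begin{proof}
Translate a chain with end point $z$ by a general element of the stabilizer of $z$ in $\PGL_{d+1}$. Its last line becomes a general line through $z$. Its other lines and its points other than $z$ become general, and each spoke $\overline{c_je_a}$ becomes a general line through $e_a$. This takes care of incidences with the old configuration and with $\Sigma$.

The hyperplane spanned by the chain contains no vertex, so $\overline{c_je_a}$ meets the chain only in $c_j$. Finally, a line $\overline{c_ic_j}$ does not contain $z$ because $d\geq3$. It is therefore general and misses the edges. Hence $\overline{c_ie_a}$ and $\overline{c_je_b}$ are disjoint for $i\neq j$ and $a\neq b$.
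\end{proof}

A \emph{construction} enlarges an admissible configuration over $R$ by finitely many steps of the following kinds:
\begin{enumerate}
\item[(a)] choose a point of $\PP^d$;
\item[(b)] choose a point on a line that has been constructed;
\item[(c)] add a point or a line that depends rationally, over $R$, on the earlier choices.
\end{enumerate}
The choices range over a smooth $R$-scheme with irreducible reduction. We call the construction \emph{admissible} if general choices over $k$ lead to an admissible configuration, all of whose incidences hold identically over $R$.

\begin{Lemma}\label{lem:anchor}
In an admissible construction, one can make the choices over $R$, and attach $d$ chains to each point of type {\rm (a)} and one chain to each point of type {\rm (b)}, such that the following holds.
\begin{enumerate}
\item The result is admissible, and the new anchors are canonical lifts of torsion points in $\GG_0$.
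\item A point of type {\rm (a)} is the transversal intersection of the hyperplanes spanned by its $d$ chains. A point of type {\rm (b)} is the transversal intersection of its line with the hyperplane spanned by its chain.
\end{enumerate}
The tuple of anchors may be required to reduce into any given dense open set.
\end{Lemma}

\begin{proof}
Let $s$ be the number of chains. A point of $(\PP^d_R)^{ds}$ spans $s$ hyperplanes, these determine the choices one after another by the rule in (2), and the chains are then determined as well. Consider the points of $(\PP^d_k)^{ds}$ at which this procedure is defined and gives an admissible configuration with only the prescribed incidences. They form an open set. Every lift of such a point to $R$ gives an admissible configuration over $R$.

This open set is not empty. Indeed, make general choices over $k$, and then attach general chains one at a time, using Lemma \ref{lem:chain}. A general chain with end point $z$ spans a general hyperplane through $z$, so the intersections in (2) are transversal. The lemma now follows from the density of torsion points.
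\end{proof}

We refer to this as \emph{anchoring} the construction.

\subsection{Encoding the base}\label{subsec:equations}

The \emph{cross-ratio} of four collinear points with distinct reductions is the value of the fourth in the coordinate in which the first three are $\infty,0,1$. Call an element $y$ of a local ring \emph{nondegenerate} if $y$ and $1-y$ are units. We first describe $\That$ by equations between nondegenerate elements.

\begin{Lemma}\label{lem:system}
Let $v_1,\dots,v_n\in R$ be nondegenerate. There is a finite system of equations of the forms
$$
 Y_aY_b=Y_c\qquad\text{and}\qquad Y_a+Y_b=1\quad(a\neq b)
$$
in variables $Y_0,Y_1,\dots$, and a solution by rational functions $y_a(\theta)$ over $R$, with $y_0=\theta$ and $y_i=v_i$ for $1\leq i\leq n$, such that the following holds for general $\theta_0\in k$. The values $y_a(\theta_0)\in k$ are defined and nondegenerate. The solutions in $A$ lifting them correspond bijectively to the pairs $(\tau,\theta_A)$, with $\tau\in\That(A)$ and $\theta_A\in A$ a lift of $\theta_0$, by $Y_a=(\tau y_a)(\theta_A)$.
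\end{Lemma}

\begin{proof}
We may assume that $T$ is affine and that the $v_i$ are functions on $T$. The ring $\OO(T)$ has a finite presentation with generators $b_i$, where $b_i=v_i$ for $i\leq n$, and relations of the forms $b_i+b_j=b_h$, $b_ib_j=b_h$ and $b_u=1$. For an element of $A$ that reduces to $1$, the last relation is equivalent to $b_ub_u=b_u$, so we replace it by that. Adding generators, we may assume that every relation $b_ib_j=b_h$ is accompanied by a relation $b_i+b_j=b_s$.

Put $x_i=\theta+b_i$. The additive and the multiplicative relations are then equivalent to
$$
 (\theta^2+x_i)+x_j=(\theta^2+x_h)+\theta
 \qquad\text{and}\qquad
 x_ix_j+\theta=\theta x_s+x_h .
$$
Introduce variables for $\theta$, for the $x_i$, for each intermediate result in these equations, and for the common value of their two sides. Introduce also variables for the $v_i$, subject to $\theta+v_i=x_i$. We obtain a system of equations $Y_aY_b=Y_c$ and $Y_a+Y_b=Y_c$ with the required solutions. Apart from the $v_i$, all values are monic polynomials of positive degree in $\theta$, hence nondegenerate at a general $\theta_0$.

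Finally, replace each equation $Y_a+Y_b=Y_c$ by $UY_c=Y_a$, $VY_c=Y_b$ and $U+V=1$, with new variables $U,V$. Their values are units with sum $1$, and so they are nondegenerate.
\end{proof}

Next, we impose equalities of cross-ratios. Let $\rho$ and $\rho'$ be disjoint marked lines that carry quadruples $(a_i)$ and $(a'_i)$ of marked points with the same cross-ratio over $R$. A \emph{bridge} between the quadruples is the following construction. Choose points $b_1,b_2$, let $\rho''$ be the line through them, and choose $b_3\in\rho''$. Let $b_4\in\rho''$ be the point for which $(b_i)$ has the given cross-ratio. Add the lines $\ell_i=\overline{a_ib_i}$ and $\ell'_i=\overline{a'_ib_i}$. Choose a point on $\ell_1$, add the line $\sigma$ through it that meets all four $\ell_i$, and mark the points $\sigma\cap\ell_i$. Construct $\sigma'$ from the $\ell_i'$ in the same way.

\begin{Lemma}\label{lem:bridge}
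A bridge is an admissible construction. In every deformation of it, the two quadruples have the same cross-ratio. The deformed bridge is determined by these quadruples and by its points of types {\rm (a)} and {\rm (b)}.
\end{Lemma}

\begin{proof}
Write $\rho=\PP(V)$ and $\rho''=\PP(V'')$, over any local ring. A line $\sigma$ that is disjoint from $\rho$ and $\rho''$ and meets $\ell_1$ and $\ell_2$ lies in $\PP(V\oplus V'')$. It is thus the graph of an isomorphism $V\to V''$. It meets $\ell_i$ if and only if this isomorphism takes $a_i$ to $b_i$. Such an isomorphism exists exactly when the cross-ratios agree. It is then unique up to a unit, and this unit is fixed by the point $\sigma\cap\ell_1$. This proves that $\sigma$ and $\sigma'$ exist, as well as the last two assertions.

It remains to check general position over $k$. Parametrize $\rho,\rho',\rho''$ by linear maps $\iota,\iota',\iota'':k^2\to k^{d+1}$, so that the three quadruples are the images of one quadruple in $\PP^1$. Then $\sigma$ and $\sigma'$ are the images of $\iota''+\lambda\iota$ and $\iota''+\lambda'\iota'$, and the choices amount to $\iota''$ and $\lambda,\lambda'\in k^\times$. For general $\iota''$, the lines $\rho'',\sigma,\sigma'$ and the new points are general, while $\ell_i$ and $\ell'_i$ are general lines through $a_i$ and $a'_i$. This takes care of incidences with the old configuration and with $\Sigma$.

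The lines $\rho,\rho'',\sigma$ and the $\ell_i$ lie in opposite rulings of a smooth quadric surface, so they meet only as prescribed. The same holds for $\rho',\rho'',\sigma'$ and the $\ell'_i$. To compare the two halves, we may take $\iota'$ general as well, since $\GL_{d+1}$ acts transitively on pairs of disjoint parametrized lines. With the first half fixed, $\sigma'$ is then a general line and $\ell'_i$ is a general line through $b_i$. So there are no further incidences.
\end{proof}

\begin{Proposition}\label{prop:K0}
There is an admissible configuration $\K_0$ over $R$ that contains finitely many torsion points of $\GG_0$, its anchors, and all their spokes, such that the following holds.
\begin{enumerate}
\item Every deformation of $K_0$ in which the vertices and the anchors are canonical equals $\tau^*\K_0$ for a unique $\tau\in\That(A)$.
\item Property {\rm (2)} of Theorem \ref{thm:lines} holds.
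\item Let $\Sigma'$ be the union of $\Sigma$ and of the lines of $K_0$ other than the edges and the spokes of anchors. Then $\Sigma'$ misses the edges and contains every marked point other than the vertices.
\end{enumerate}
\end{Proposition}

\begin{proof}
We perform two constructions and anchor each of them.

The first one turns the $q_i$ into cross-ratios. For each $q=q_i$, choose a point $c$, add the line $\overline{cq}$, and choose points $w_0,\dots,w_d$ on it. This is admissible. After anchoring, $w_j$ is cut out by a hyperplane $\{\kappa_j=0\}$, and we may assume that the linear forms $\kappa_0,\dots,\kappa_d$ are independent. The cross-ratio of $(c,q,w_0,w_j)$ is
\begin{equation}\label{eq:read}
 \frac{\kappa_j(q)\,\kappa_0(c)}{\kappa_0(q)\,\kappa_j(c)},\qquad 1\leq j\leq d .
\end{equation}
Let $v_1,\dots,v_n\in R$ be the list of these cross-ratios for all $q_i$, and apply Lemma \ref{lem:system} to it.

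The second construction encodes the resulting system. A \emph{ruler} is a line through two chosen points $\infty$ and $0$, together with a chosen point $1$ on it. For each variable $Y_a$, take a ruler $\rho_a$. On $\rho_0$, choose a fourth point, and let $\theta$ be its coordinate. On every other $\rho_a$, mark the point with coordinate $y_a=y_a(\theta)$. For each equation $Y_aY_b=Y_c$, take a further ruler and mark $y_a$ and $y_c$ on it. These have distinct reductions because $y_b$ is nondegenerate. The rulers are general lines, so they are disjoint from each other and from all earlier lines. Now build bridges
\begin{itemize}
\item for each equation $Y_aY_b=Y_c$, from the quadruples $(\infty,0,1,y_a)$, $(\infty,0,y_a,y_c)$ and $(\infty,0,1,y_c)$ on its ruler to the quadruples on $\rho_a$, $\rho_b$ and $\rho_c$, respectively;
\item for each equation $Y_a+Y_b=1$, from $(\infty,1,0,y_a)$ on $\rho_a$ to the quadruple on $\rho_b$;
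\item for each $v_i$, from the quadruple that defines it to the quadruple on $\rho_i$.
\end{itemize}
Lastly, consider the $q_i$ and all points of types (b) and (c) from both constructions. Join each of them to two new points of type (a). The second construction is admissible by Lemma \ref{lem:bridge}. Anchoring it gives $\K_0$.

Assertion (3) holds by construction. For (2), list first the vertices, then the anchors, then the inner points $z_2,\dots,z_{d-1}$ of the chains, then the points of type (a), and then all remaining points.

To prove (1), consider a deformation $K_A$ with canonical vertices and anchors. By Lemma \ref{lem:bridge}, the cross-ratios on the deformed rulers $\rho_a$ solve the system. By Lemma \ref{lem:system}, they come from a unique pair $(\tau,\theta_A)$. We claim that $K_A=\tau^*\K_0$. Both have the same anchors, so their chains span the same hyperplanes. Hence they have the same points of type (a), the same rulers, and the same points of type (b) on the rulers. In particular, $\theta_A=\tau(\theta)$. It follows that all bridged cross-ratios agree, and so do all marked points on the rulers. By \eqref{eq:read}, the points $q_i$ agree, and therefore so do the $w_j$. The bridges agree by Lemma \ref{lem:bridge}, and the chains agree because their end points do. Every marked line contains two marked points, and the claim follows. Finally, $\tau$ is unique because it is determined by the cross-ratios on the $\rho_a$.
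\end{proof}

\subsection{Fixing the anchors}\label{subsec:grid}

We now add a grid of spokes, leaving out those that would cause unwanted incidences. The point is that the rest of the grid is still rigid.

\begin{proof}[Proof of Theorem \ref{thm:lines}]
Let $\GG_1\subset\GG_0$ be the open set of points whose spokes miss $\Sigma'$. We claim that it meets every plane $\Pi=\langle c,e_i,e_j\rangle$ with $c$ an anchor and $i\neq j$. A general point $g\in\Pi$ lies in $\GG_0$, since $c$ does. For $a\notin\{i,j\}$, the spokes $\overline{ge_a}$ form a family of dimension $2$, whereas the lines through $e_a$ that meet $\Sigma'$ form a family of dimension at most $1$. For $a\in\{i,j\}$, the spokes lie in $\Pi$, and $\Pi\cap\Sigma'$ is finite because it misses the line $\overline{e_ie_j}$. This proves the claim.

We may thus choose a homogeneous polynomial $F$, of degree $\delta$ say, such that $\{F\neq0\}\subset\GG_1$ and $F$ vanishes identically on none of these planes. Let $N=\nu^r>2d\delta$ be so large that it kills all anchors, and put
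$$
 S\,=\,\{g\in\GG \,:\, g^N=1,\ F(g)\neq0\}.
$$
We obtain $K_r$ from $K_0$ by adding the spokes of all points of $S$ and marking all intersection points of spokes.

Two distinct spokes of $N$-torsion points can meet only in a vertex or in an $N$-torsion point, and a spoke meets the edges only in its vertex. The new spokes miss $\Sigma'$ and $B'$. Every new marked point lies on a new spoke, so it lies outside $\Sigma'$, and outside $B$ by Lemma \ref{lem:boxall}. Thus $K_r$ is admissible. The new incidences also hold for the canonical lifts, and these define $\K_r$. Properties (2) and (3) are clear.

To prove (1), let $K_A$ be a deformation of $K_r$. After a projective transformation, its vertices are canonical. For $g\in S$ and indices $a\neq b$, let $f_{ab}(g)\in1+\mm$ be the value of $x_a/x_b$ at the deformed point, divided by its value at the canonical lift. We have $f_{ab}f_{bn}=f_{an}$. If $g,g'\in S$ differ only in one coordinate $i\notin\{a,b\}$, then they lie on one spoke through $e_i$, and so $f_{ab}(g)=f_{ab}(g')$.

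\emph{Step 1: $f_{ab}(g)$ depends only on $g_a/g_b$.} Let $g,g'\in S$ have the same coordinates $g_a$ and $g_b=1$. For $h\in\mu_N^{d-1}$, replace the other coordinates of $g$ by those of $h$, one at a time, and do the same for $g'$. The value of $F$ at each of the $2(d-1)$ points obtained is a polynomial in $h$. It is not the zero polynomial, as we see by taking for $h$ the coordinates of $g$, respectively $g'$. The product of these polynomials has degree less than $N$, so it is nonzero at some $h\in\mu_N^{d-1}$. For this $h$, all the points lie in $S$, and hence $f_{ab}(g)=f_{ab}(g')$. We write $f_{ab}(g)=\varphi_{ab}(g_a/g_b)$. Varying $g_a$, we see that $\varphi_{ab}$ is defined at all but at most $\delta$ elements of $\mu_N$.

\emph{Step 2: $\varphi_{ab}$ is constant.} Choose a third index $n$. Let $x,x'$ lie in the domain of $\varphi_{ab}$, and represent them by $g,g'\in S$ with $g_b=g'_b=1$. For all but at most $2\delta$ elements $y\in\mu_N$, both points stay in $S$ when their $n$-th coordinates are replaced by $y^{-1}$. For such $y$, the identity $f_{ab}f_{bn}=f_{an}$ gives
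$$
 \frac{\varphi_{ab}(x')}{\varphi_{ab}(x)}\,=\,\frac{\varphi_{an}(x'y)}{\varphi_{an}(xy)} .
$$
Since $N>2\delta$, every $u\in\mu_N$ has the form $x'/x$. Therefore $\varphi_{an}(uw)/\varphi_{an}(w)$ is defined and takes one value $\Delta(u)$ for all but at most $2\delta$ elements $w\in\mu_N$. Since $N>6\delta$, for given $u,u'$ there is a $w$ that computes both $\Delta(u')$ and $\Delta(uu')$, and for which $u'w$ computes $\Delta(u)$. So $\Delta:\mu_N\to1+\mm$ is a homomorphism. It is trivial because $N$ is invertible in $A$. Hence $\varphi_{ab}(x')=\varphi_{ab}(x)$.

After a diagonal transformation, all points of $S$, and so all new spokes, are therefore canonical.

\emph{Step 3: the anchors are canonical.} Let $c$ be an anchor, and let $i,j,j'$ be distinct indices. Since $F$ does not vanish identically on $\langle c,e_i,e_j\rangle$, the spoke $\overline{ge_j}$ contains a point of $S$ for all but at most $\delta$ of the $N$-torsion points $g\in\overline{ce_i}$. The same holds for $j'$. Choose $g$ that works for both. It is the intersection of two canonical spokes, so it is a marked point and it is canonical. Hence $\overline{ce_i}$ is canonical. This holds for every $i$, and so $c$ is canonical.

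By Proposition \ref{prop:K0}, the transformed $K_A$ now equals $\tau^*\K_r$ for a unique $\tau$. A projective transformation that fixes the vertices and an anchor is the identity, which gives the uniqueness of $\gamma$.
\end{proof}

\section{Pulling back to a family}\label{sec:pullback}

In this section, we prove Theorem \ref{thm:main}. In \S\ref{subsec:cover} we choose a finite map to $\PP^d$ and a curve that rigidifies it. In \S\ref{subsec:descent} we show that this map deforms along with the preimage of a configuration. We combine the two results in \S\ref{subsec:proof}. All data that we construct over $R$ descend to an \'etale neighborhood of $t$, so we regard $\X$ as a scheme over $R$.

\subsection{A finite map and a rigidifying curve}\label{subsec:cover}

By Serre vanishing and duality, there is a very ample invertible sheaf $\mathcal L$ on $\X$ whose reduction $L$ satisfies $H^1(X,L)=0$ and
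\begin{equation}\label{eq:vanishing}
 H^i(X,L^{-j})=0\qquad\text{for } i<d \text{ and } j>0 .
\end{equation}
We choose $d+1$ general sections of $\mathcal L$. They define a finite flat morphism $\pi:\X\to\PP^d_R$, whose reduction we also call $\pi$. By Bertini's theorem, $\pi$ is generically \'etale on $X$, and the open set $\Omega$ of lines in $\PP^d_k$ with smooth preimage is not empty. Let $B\subset\PP^d_k$ be a hypersurface that contains the branch locus and all points lying on no line in $\Omega$.

Let $C\subset X$ be the preimage of any line $\ell$. The Koszul complex and \eqref{eq:vanishing} show that $H^1(X,\I_C)=0$, and that $H^0(X,\I_C\otimes L)$ is the space of linear forms vanishing on $\ell$. In particular,
\begin{equation}\label{eq:koszul}
 H^0(C,\OO_C)=k,\qquad\text{and}\qquad H^1(X,\OO_X)\to H^1(C,\OO_C)\ \text{ is injective.}
\end{equation}

\begin{Lemma}\label{lem:D}
There is a smooth curve $\D\subset\X$ over $R$ whose reduction $D$ is embedded by $\pi$, is connected and not contained in $\pi^{-1}(B)$, and satisfies
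$$
 H^1(X,\I_D\otimes\Theta_X)\,=\,H^0(X,\I_D\otimes\pi^*\Theta_{\PP^d})\,=\,0 .
$$
\end{Lemma}

\begin{proof}
Let $\D$ be the zero scheme of $d-1$ general sections of $\mathcal L^n$ with $n\gg0$. The vanishing follows from the Koszul complex, Serre duality and Serre vanishing. Only the assertion that $\pi$ embeds $D$ needs an argument.

For $D$ to contain a given subscheme of length $2$ is a condition of codimension $2d-2$. So it suffices to show that the subschemes of length $2$ lying in fibers of $\pi$ form a family of dimension at most $2d-3$. Pairs of points form a family of dimension $d\leq2d-3$. The locus where $d\pi=0$ is disjoint from the preimage of a line in $\Omega$. That preimage meets every divisor, so the locus has codimension at least $2$. The tangent directions killed by $d\pi$ thus form a family of dimension at most $(d-2)+(d-1)$ over this locus, and at most $(d-1)+(d-2)$ over its complement.
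\end{proof}

Put $\Sigma=\pi(D)$. We choose $P_1,\dots,P_m\in\D(R)$ with distinct reductions outside $\pi^{-1}(B)$, and put $q_i=\pi(P_i)$. Taking enough of them, we may assume that no nonzero section of the normal bundle $N_{\Sigma/\PP^d}$ vanishes at the reductions of all the $q_i$.

\begin{Proposition}\label{prop:rigid}
Let $(X_A,\pi_A,D_A)$ and $(X'_A,\pi'_A,D'_A)$ be deformations of $(X,\pi,D)$. Suppose that, for each $i$, the curves $\pi_A(D_A)$ and $\pi'_A(D'_A)$ contain a common $A$-point with the same reduction as $q_i$. Then the two deformations are isomorphic over $\PP^d_A$.
\end{Proposition}

\begin{proof}
The two images are deformations of $\Sigma$. If they agree over $A_0$, then they differ by a section of $N_{\Sigma/\PP^d}$ that vanishes at the reductions of the $q_i$. By induction they are equal, and this identifies $D_A$ with $D'_A$.

Suppose that an isomorphism as required, equal to this identification on the curves, has been constructed over $A_0$. Since $X'_A$ is smooth, it extends locally to a map $X_A\to X'_A$ that is the identity on $D_A$. The local extensions form a torsor under $\I_D\otimes\Theta_X$, so there is a global extension $h$ by Lemma \ref{lem:D}. The maps $\pi'_A\circ h$ and $\pi_A$ agree over $A_0$ and on $D_A$. They therefore differ by a section of $\I_D\otimes\pi^*\Theta_{\PP^d}$, which is zero.
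\end{proof}

\subsection{Deforming the finite map}\label{subsec:descent}

We apply Theorem \ref{thm:lines} to $B,\Omega,\Sigma$ and the $q_i$. The preimages of the points and lines of $K_r$ form a configuration $\pi^{-1}(K_r)$ in $X$. We need three lemmas to see that its deformations are again preimages. In them, $X_A$ is a deformation of $X$, and $L_A$ denotes a deformation of $L$ on $X_A$. Note that $H^0(C_A,\OO_{C_A})=A$ for every deformation $C_A$ of the preimage of a line, by \eqref{eq:koszul}.

\begin{Lemma}\label{lem:linear}
Let $C$ be the preimage of a line in $\Omega$, and let $C_A\subset X_A$ be a deformation that is cut out by $d-1$ sections of $L_A$. Then $C_A$ determines $L_A$ up to isomorphism, and these sections form a basis of $H^0(X_A,\I_{C_A}\otimes L_A)$.
\end{Lemma}

\begin{proof}
The normal bundle of $C_A$ is the restriction of $L_A^{\oplus(d-1)}$. If $L'_A$ is a second such sheaf and $M=L'_A\otimes L_A^{-1}$, then $M^{\oplus(d-1)}$ is therefore trivial on $C_A$. So $M|_{C_A}$ is globally generated and has trivial reduction, and hence it is trivial. By \eqref{eq:koszul} and induction on $A$, the sheaf $M$ is trivial. The second assertion holds because $\I_{C_A}\otimes L_A$ is flat over $A$ and the sections lift a basis of $H^0(X,\I_C\otimes L)$.
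\end{proof}

\begin{Lemma}\label{lem:through}
Let $z\notin B$. Let $s_1,\dots,s_d\in H^0(X_A,L_A)$ lift a basis of the linear forms vanishing at $z$, and let $Z_A$ be their zero scheme. Let $C$ be the preimage of a line in $\Omega$ through $z$. Then every deformation $C_A\supset Z_A$ of $C$ is cut out by $d-1$ linear combinations of the $s_i$.
\end{Lemma}

\begin{proof}
The scheme $Z_A$ is \'etale over $A$, so it is a Cartier divisor on $C_A$. The $s_i$ generate $L_A|_{C_A}(-Z_A)$. The reduction of this sheaf is trivial, so one of them, say $s_d$, generates it. Then $s_i=a_is_d$ on $C_A$ with $a_i\in A$. The zero scheme of the $s_i-a_is_d$ contains $C_A$ and has the same reduction. It equals $C_A$ because $C_A$ is flat.
\end{proof}

\begin{Lemma}\label{lem:fibration}
Let $z\notin B$. Every dense set of lines in $\Omega$ through $z$ has a finite subset $\Phi$ with the following property. Suppose that $Z=\pi^{-1}(z)$ deforms to $Z_A\subset X_A$, and that for each $\ell\in\Phi$, the curve $\pi^{-1}(\ell)$ has a deformation in $X_A$ containing $Z_A$. Then there are an $L_A$ and sections $s_1,\dots,s_d$ of it that lift a given basis of the linear forms vanishing at $z$ and have zero scheme $Z_A$.
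\end{Lemma}

\begin{proof}
Let $f:X'\to X$ be the blow-up in $Z$, with exceptional divisor $E$. Projection from $z$ gives a flat morphism $\phi:X'\to\PP^{d-1}$, whose fibers are the preimages of the lines through $z$. By \eqref{eq:koszul}, we have $\phi_*\OO_{X'}=\OO$, and $R^1\phi_*\OO_{X'}$ is locally free and commutes with base change. Write $\Theta$ for the tangent sheaf of $\PP^{d-1}$. Since $H^1(\Theta)=0$, the Leray spectral sequence embeds $H^1(X',\phi^*\Theta)$ into $H^0(R^1\phi_*\OO_{X'}\otimes\Theta)$. A section of a locally free sheaf that vanishes on a dense set is zero. Thus we can choose $\Phi$ such that
\begin{equation}\label{eq:restriction}
 H^1(X',\phi^*\Theta)\,\to\,\bigoplus_{\ell\in\Phi}H^1(\pi^{-1}(\ell),\phi^*\Theta)
\end{equation}
is injective.

Let $X'_A$ be the blow-up of $X_A$ in $Z_A$. It contains the strict transforms of the given curves. Suppose that $\phi$ has been extended over $A_0$. On each of these curves, the extension factors through an $A_0$-point of $\PP^{d-1}$, since the curve has only constant functions. On the curve it therefore extends over $A$. So the obstruction to extending it to $X'_A$ lies in the kernel of \eqref{eq:restriction}. By induction, $\phi$ extends to $\phi_A:X'_A\to\PP^{d-1}_A$.

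The sheaf $\phi_A^*\OO(1)\otimes\OO(E_A)$ is a deformation of $f^*L$. Since $Rf_*\OO_{X'}=\OO_X$, it is the pull-back of some $L_A$. The coordinates of $\phi_A$ give sections of $L_A$ that vanish on $Z_A$. Their zero scheme has reduction $Z$, and so it equals $Z_A$.
\end{proof}

By Theorem \ref{thm:lines}(3), we may fix $r$ so large that $K=K_r$ contains a set $\Phi$ as in Lemma \ref{lem:fibration} for both $z=e_0$ and $z=e_1$. We put $\K=\K_r$.

\begin{Proposition}\label{prop:descent}
Every deformation of $(X,\pi^{-1}(K))$ has the form $(X_A,\pi_A^{-1}(K_A))$ for a deformation $\pi_A:X_A\to\PP^d_A$ of $\pi$ and a deformation $K_A$ of $K$. The map $\pi_A$ is unique up to an element of $\PGL_{d+1}(A)$ reducing to the identity.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:fibration}, the deformed points over $e_0$ are the zero scheme of sections $s_1,\dots,s_d$ of some $L_A$ that lift $x_1,\dots,x_d$. Those over $e_1$ are the zero scheme of sections $s'_0,s'_2,\dots,s'_d$ of some $L'_A$ that lift $x_0,x_2,\dots,x_d$. Let $C_A$ be the deformed curve over the edge $\overline{e_0e_1}$. By Lemma \ref{lem:through}, after linear substitutions reducing to the identity, $C_A$ is cut out both by $s_2,\dots,s_d$ and by $s'_2,\dots,s'_d$. By Lemma \ref{lem:linear}, we may identify $L'_A$ with $L_A$, and these two lists span the same $A$-module. We put
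$$
 \pi_A\,=\,(s'_0:s_1:\dots:s_d).
$$

Call a marked point or line of $K$ \emph{standard} if the deformation of its preimage is the preimage under $\pi_A$ of a point or line of $\PP^d_A$. By construction, $e_0$ and $e_1$ are standard. By Lemma \ref{lem:through}, a marked line through a standard point is standard.

Suppose that a marked point $z$ lies on two standard lines, with deformations $\ell_A$ and $\ell'_A$. The scheme $\ell_A\cap\ell'_A$ reduces to one reduced point, so it has at most one section over $A$. All deformed points over $z$ map to this section. Since $\pi$ is \'etale over $z$, they form its whole preimage, and so $z$ is standard. By Theorem \ref{thm:lines}(2), all marked points and lines are standard. Their deformations inherit the incidences from $X_A$, and they form the required $K_A$.

For uniqueness, Lemma \ref{lem:linear} shows that the deformed curves $C_A$ determine $L_A=\pi_A^*\OO(1)$. The marked lines have no common point. So the span of the coordinates of $\pi_A$ is the sum of the modules $H^0(X_A,\I_{C_A}\otimes L_A)$, and it is determined as well.
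\end{proof}

\subsection{The universal family}\label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $R$ is strictly henselian, the preimage of each marked point of $\K$ is a disjoint union of sections of $\X$. Let $\Gamma$ consist of these sections, the preimages of the marked lines, and the curve $\D$. For a marked line $\ell$ of $K$, the scheme $D\cap\pi^{-1}(\ell)$ is isomorphic to $\Sigma\cap\ell$. The marked points that meet $D$ are the $P_i$, and these lie on $\D$. As $\K$ is admissible, it follows that $\Gamma$ is a configuration in $\X$. Let $\Y$ be its blow-up. By Proposition \ref{prop:blowup}, it suffices to study deformations of the reduction of $(\X,\Gamma)$.

Let $(X_A,\Gamma_A)$ be such a deformation, and let $D_A\in\Gamma_A$ be the deformation of $D$. Proposition \ref{prop:descent} provides $\pi_A$ and $K_A$. By Theorem \ref{thm:lines}(1), we may assume that $K_A=\tau^*\K$ for some $\tau\in\That(A)$. Since $D_A$ contains the deformations of the $P_i$, its image contains the points $\tau(q_i)$. So does the image of $\tau^*\D$. By Proposition \ref{prop:rigid}, there is an isomorphism $X_A\cong\tau^*\X$ over $\PP^d_A$ that takes $D_A$ to $\tau^*\D$. It then takes $\Gamma_A$ to $\tau^*\Gamma$. Thus $\That(A)\to\Def_Y(A)$ is surjective.

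Now let $h:\tau^*(\X,\Gamma)\to\tau'^*(\X,\Gamma)$ be an isomorphism of deformations. By the uniqueness in Proposition \ref{prop:descent}, it covers some $\gamma\in\PGL_{d+1}(A)$ that reduces to the identity and satisfies $\gamma\cdot\tau^*\K=\tau'^*\K$. By Theorem \ref{thm:lines}(1), we have $\tau=\tau'$ and $\gamma=1$. This proves injectivity. Moreover, $h$ is then the identity on the dense open set where $\pi$ is \'etale, and hence everywhere. Applied to the trivial deformation over $k[\varepsilon]/(\varepsilon^2)$, this gives $H^0(Y,\Theta_Y)=0$.
\end{proof}

\section{Consequences and sharpness}\label{sec:consequences}

In this section, we deduce the two corollaries and prove Theorem \ref{thm:sharp}.

\begin{proof}[Proof of Corollary \ref{cor:lifting}]
Every lift $X_A$ of $X$ is projective. Indeed, the obstructions to lifting an invertible sheaf are additive and killed by $p$, so a suitable $p$-power of an ample sheaf lifts.

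For (2), descend a lift over $W_n(k)$ to a smooth projective scheme over a finitely generated subring of $W_n(k)$, and let $T$ be the spectrum of this subring. Then $\That(W_n(k))$ is not empty, and $\That(A)$ is empty whenever $p^nA\neq0$. So Theorem \ref{thm:main} gives (2). Assertion (1) is the case $n=1$.

For (3), note that $A$ is finitely presented over $W_n(k)=\bigcup_qW_n(\FF_q)$ for some $n$. Thus $A=A_1\otimes_{W(\FF_q)}W(k)$ for some $q$ and some finite ring $A_1$, over which $X_A$ has a smooth projective model. For $T=\Spec A_1$, we have $\That=\Hom_{W(k)}(A,-)$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
For (1), take $\X=\PP^d_T$. For (2), take a smooth projective model over a finite field, or over an open subset of the spectrum of the ring of integers of a number field. Then $\That(k[\varepsilon]/(\varepsilon^2))$ is a single point, and so $H^1(Y,\Theta_Y)=0$.
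\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
For (1), we may assume that the center $Z$ is a disjoint union of points and smooth curves. Let $Y$ be the blow-up, and suppose that its deformation ring is $W_n(k)$. Then $H^1(Y,\Theta_Y)=0$. By the proof of Proposition \ref{prop:blowup}, the map $H^0(\Theta_{\PP^3})\to H^0(N_{Z/\PP^3})$ is surjective, so $h^0(N_{Z/\PP^3})\leq15$. A smooth space curve $C$ has $\chi(N_{C/\PP^3})=4\deg C$. Hence every curve in $Z$ has degree at most $3$, and is a plane curve or a twisted cubic. So $Z$ lifts to $\PP^3_{W(k)}$, and $Y$ lifts to $W(k)$, a contradiction.

In (2), one implication is Theorem \ref{thm:main}. Conversely, let $f:Y\to X$ be a birational morphism from a smooth projective variety. We have $Rf_*\OO_Y=\OO_X$ by \cite[Corollary 3.2.4]{CR}, and so $H^2(Y,\OO_Y)=0$. Embed $X$ and $Y$ into projective spaces by invertible sheaves with vanishing $H^1$. Consider the scheme, locally of finite type over $\ZZ$, that parametrizes a smooth subscheme of each of the two projective spaces together with a morphism between them. Let $T$ be an affine neighborhood of the point $t$ defined by $f$.

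Every deformation $Y_A$ blows down to a deformation $f_A:Y_A\to X_A$. The two invertible sheaves and their sections lift, so $f_A$ comes from $\That(A)$. On the other hand, every $f_A$ that comes from $\That(A)$ satisfies $f_{A*}\OO_{Y_A}=\OO_{X_A}$, so $X_A$ is the blow-down of $Y_A$. Thus $\That$ and $\Def_Y$ have the same image in $\Def_X$.
\end{proof}

\end{document}
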